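# Crainic–Moerdijk homology computes the Baum–Connes K-theory of Hausdorff étale groupoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every second countable, locally compact, Hausdorff étale groupoid, we identify the complexified domain of the Baum–Connes assembly map with the Crainic–Moerdijk homology of the groupoid of torsion loops. We allow arbitrary isotropy, dimension and separable coefficient algebras. This proves the revised rational HK conjecture of Deeley and Willett. It also lifts the Leray spectral sequence and the Verdier and Poincaré duality theorems of Crainic and Moerdijk to K-theory.

## 1. Introduction

Throughout, *groupoid* means second countable, locally compact, Hausdorff étale groupoid. Spaces acted upon are second countable, locally compact and Hausdorff. C\*-algebras are separable, bisections are open, and dimension means covering dimension.

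Let $G$ be a groupoid with unit space $X$. Let $X_n$ be the space of $g\in G$ of order $n$ with $s(g)=r(g)$. Since $X$ is open and closed in $G$, each $X_n$ is open in the closed set of all loops. Put
$$\hat X=\bigsqcup_{n\ge1}X_n,\qquad \hat G=G\ltimes \hat X,$$
where $G$ acts by conjugation. The component $n=1$ of $\hat G$ is $G$ itself.

We write $K_*^{\rm top}(G;A)$ for the domain of the assembly map to $K_*(A\rtimes_rG)$, and omit $A$ when $A=C_0(X)$.

### Previously known results

Crainic and Moerdijk [CM] constructed a sheaf homology for étale groupoids. Their main results are a Leray spectral sequence, which implies Morita invariance, and Verdier and Poincaré duality [CM, 4.4, 4.6, 5.12, 5.13]. They suggested that the theory should play a role in the Baum–Connes conjecture. The expected relation is
$$K_i^{\rm top}(G)\otimes\mathbb C\;\cong\;\bigoplus_{k\in\mathbb Z}H_{i+2k}(\hat G;\mathbb C).\tag{1}$$
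The strongest earlier results I know are the following.

* Deeley and Willett [DW] proved (1) for **transformation groupoids** of discrete groups on spaces of finite cohomological dimension. They built on Baum–Connes [BC], Baum–Schneider and Raven. They conjectured that (1), with $K_i(C_r^*G)$ on the left, holds whenever $G$ satisfies the rational Baum–Connes conjecture and $\hat X$ has finite cohomological dimension [DW, Conjecture 0.1].
* Proietti and Yamashita [PY2] proved (1), over $\mathbb Q$, for **ample groupoids with torsion-free isotropy**. For that class they also have an integral spectral sequence with coefficients [PY1]. In [PY2] they announce an extension to non-ample groupoids using higher cosheaves. They exclude torsion because no Bredon homology for groupoids is available.

### New results

**Theorem A.** *The isomorphism (1) holds for every groupoid $G$.*

No dimension hypothesis is needed. Section 2 extends the definition of $H_*$ to infinite dimension.

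**Corollary.** *The Deeley–Willett conjecture is true. In particular, by Tu's theorem [T] that amenable groupoids satisfy the Baum–Connes conjecture, every amenable $G$ satisfies*
$$K_i(C_r^*G)\otimes\mathbb C\cong\bigoplus_kH_{i+2k}(\hat G;\mathbb C).$$

Let $A$ be a $G$-C\*-algebra and let $g\in X_n$ be a loop at $x$. Write $K_q^\sharp(A_x,g)$ for the $e^{2\pi i/n}$-eigenspace of the dual automorphism on $K_q(A_x\rtimes\langle g\rangle)\otimes\mathbb C$ (see Section 3).

**Theorem B.** *Let $A$ be a $G$-C\*-algebra.*

1. *There is an explicit cosheaf $M_A$ on $\hat G$ and an isomorphism $K_*^{\rm top}(G;A)\otimes\mathbb C\cong H_*(\hat G;M_A)$, natural in $A$.*
2. *If $\dim X<\infty$, there is a complex $\mathcal N_A$ of $\hat G$-sheaves with $\mathcal H_q(\mathcal N_A)_g=K^\sharp_q(A_{s(g)},g)$ whose Crainic–Moerdijk hyperhomology is $K_*^{\rm top}(G;A)\otimes\mathbb C$. There is a convergent spectral sequence*
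$$E^2_{pq}=H_p(\hat G;\mathcal H_q(\mathcal N_A))\Longrightarrow K^{\rm top}_{p+q}(G;A)\otimes\mathbb C .$$

Combining these theorems with the methods of [CM] lifts the main results of that paper to K-theory.

**Theorem C.** *Assume $\dim X<\infty$.*

1. *(Leray.) Let $\varphi:G\to G'$ be a continuous homomorphism to a groupoid with finite-dimensional unit space. There are $\hat G'$-sheaves $\mathcal L_q$ and a convergent spectral sequence*
$$E^2_{pq}=H_p(\hat G';\mathcal L_q)\Longrightarrow K^{\rm top}_{p+q}(G;A)\otimes\mathbb C.$$
*The stalk of $\mathcal L_q$ at $g$ is $\mathbb H_q(g/\hat\varphi;\mathcal N_A)$, where $g/\hat\varphi$ is the comma groupoid. At a unit $x$ it is $K_q^{\rm top}(x/\varphi;A)\otimes\mathbb C$. In both cases the coefficients are pulled back.*
2. *(Verdier.) With $D$ the Verdier dual and $\mathbb H^*$ Haefliger hypercohomology,*
$$\operatorname{Hom}(K_i^{\rm top}(G;A),\mathbb C)\cong\mathbb H^i(\hat G;D\mathcal N_A).$$
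3. *(Poincaré.) If $G$ is smooth and $\hat G_{[d]}$ is the $d$-dimensional part of $\hat G$, then*
$$\operatorname{Hom}(K_i^{\rm top}(G),\mathbb C)\cong\prod_{d\ge0}\prod_{k\in\mathbb Z}H^{i+d+2k}(\hat G_{[d]};or_{\mathbb C}).$$

The homology and Poincaré duality of $G$ in [CM] are the contribution of the component $n=1$. Unlike [CM], we require Hausdorffness and second countability, which are hypotheses of the KK-theory results we use.

**Method.** We thicken torsion loops to *periodic bisections*. These form a category on which an assembly map can be defined directly, and a local cofinality criterion shows that this category computes the homology of $\hat G$. Bredon homology is not needed.

Several ideas are borrowed. Assembly by homotopy colimits is due to Davis and Lück [DL]. Section 3 adapts Segal's localization theorem [S] and the Mackey functor method of Lück [Lü]. Embedding categories are due to Moerdijk, and the cosheaf form of Verdier duality to Lurie. The use of cosheaves in this problem was proposed in [PY2].

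## 2. Cosheaf homology

Complexes are unbounded chain complexes over $\mathbb C$. They are totalized by direct sums unless stated otherwise. Homotopy colimits are colimits in the derived ∞-category $D(\mathbb C)$.

We write $\mathrm{Shv}(Y)$ for the ∞-category of sheaves of spaces on $Y$, without hypercompletion. Sheafification and inverse images preserve colimits and finite limits, and agree with the usual operations on presheaves and sheaves of sets [HTT, Ch. 6].

A *cosheaf* on $Y$ is a covariant functor $M$ from open sets to complexes such that:

* $M(\emptyset)$ is acyclic;
* the square given by $V\cap W,\ V,\ W,\ V\cup W$ is a homotopy pushout;
* $H_*M$ takes directed unions to colimits.

The colimit-preserving extension of $M$ to presheaves of spaces inverts covering sieves. Indeed, a sieve is the directed union of its finitely generated subsieves, and these are handled by Mayer–Vietoris induction. The extension therefore factors through a colimit-preserving functor on $\mathrm{Shv}(Y)$.

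Let $\Lambda$ be a groupoid with unit space $Y$. The category $\mathrm{Emb}(\Lambda)$ has the open sets $V\subset Y$ as objects. A morphism $V\to V'$ is a bisection $\sigma$ with $s(\sigma)=V$ and $r(\sigma)\subset V'$. A *cosheaf on $\Lambda$* is a functor $M$ from $\mathrm{Emb}(\Lambda)$ to complexes that restricts to a cosheaf on $Y$. Put
$$H_*(\Lambda;M)=H_*\big(\operatorname{hocolim}_{\mathrm{Emb}(\Lambda)}M\big).$$

Let $h_V$ be the sheaf of sections of $s:r^{-1}(V)\to Y$. It is functorial in $V\in\mathrm{Emb}(\Lambda)$ by left multiplication. Call a functor $\theta:J\to\mathrm{Emb}(\Lambda)$ *admissible* if $\operatorname{colim}_jh_{\theta(j)}$ is terminal in $\mathrm{Shv}(Y)$.

This condition is local on $Y$. It suffices to check it on an open set meeting every orbit, because right multiplication by a bisection identifies the diagrams over its source and range.

**Lemma 2.1.** *The identity functor is admissible. If $\theta$ is admissible and $M$ is a cosheaf on $\Lambda$, then*
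$$\operatorname{hocolim}_JM\theta\to\operatorname{hocolim}_{\mathrm{Emb}(\Lambda)}M$$
*is a quasi-isomorphism.*

*Proof.* Let $\mathsf y$ be the Yoneda embedding of $\mathrm{Emb}(\Lambda)$ and let $i:\mathrm{Open}(Y)\to\mathrm{Emb}(\Lambda)$ be the inclusion. The sheafification of $i^*\mathsf y(V)$ is $h_V$. The colimit of all representable presheaves is terminal, which proves the first claim.

Let $\tilde M$ be the colimit-preserving extension of $M$ to presheaves on $\mathrm{Emb}(\Lambda)$, and put $P=\operatorname{colim}_j\mathsf y(\theta j)$. We must show that $\tilde M$ inverts $P\to1$.

The map $\mathsf y(Y)\to1$ is objectwise surjective, so its Čech nerve has colimit $1$. Hence $P\to1$ is the geometric realization of the maps
$$P\times\mathsf y(Y)^{k+1}\to\mathsf y(Y)^{k+1},\qquad k\ge0.$$
The functor $i$ identifies $\mathrm{Open}(Y)$ with the slice $\mathrm{Emb}(\Lambda)_{/Y}$ up to equivalence, so $i_!i^*Q\simeq Q\times\mathsf y(Y)$. The displayed map is therefore obtained by applying $i_!$ to
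$$i^*P\times(i^*\mathsf y(Y))^k\to(i^*\mathsf y(Y))^k .$$
By admissibility this becomes an equivalence after sheafification. Finally, $\tilde Mi_!$ factors through sheafification because $Mi$ is a cosheaf. ∎

Let $\mathcal K$ be a complex of c-soft $\Lambda$-sheaves. Then $V\mapsto\Gamma_c(V;\mathcal K)$ is a cosheaf on $\Lambda$. The bar complex of [CM, 3.1] is
$$\mathrm{Bar}(\Lambda;\mathcal K)=\operatorname{Tot}\Gamma_c(\Lambda^{(\bullet)};\mathcal K).$$
Here $\mathcal K$ is pulled back to the nerve, and the faces are given by summation along fibres.

**Lemma 2.2.** $H_*(\Lambda;\Gamma_c(-;\mathcal K))\cong H_*\mathrm{Bar}(\Lambda;\mathcal K)$.

*Proof.* Let $Q_k(V)$ be the space of strings of arrows $y\leftarrow y_0\leftarrow\dots\leftarrow y_k$ with $y\in V$. These form a simplicial space whose faces omit the $y_j$, functorially in $V\in\mathrm{Emb}(\Lambda)$. Its augmentation to $V$ has an extra degeneracy, which inserts the identity at $y$. Forgetting $y$ maps it to the nerve. All these maps are étale, so we obtain natural maps
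$$\Gamma_c(V;\mathcal K)\xleftarrow{\ \simeq\ }\operatorname{Tot}\Gamma_c(Q_\bullet(V);\mathcal K)\longrightarrow\mathrm{Bar}(\Lambda;\mathcal K).$$
It remains to show that $\operatorname{hocolim}_V\Gamma_c(Q_k(V);\mathcal K)\to\Gamma_c(\Lambda^{(k)};\mathcal K)$ is a quasi-isomorphism for each $k$.

The space $Q_k(V)$ is the étale space of the pullback of $h_V$ to $\Lambda^{(k)}$ along the vertex $y_0$. By Lemma 2.1, the colimit of these sheaves is terminal.

Apply the colimit-preserving extension of the cosheaf $\Gamma_c(-;\mathcal K)$ on $\Lambda^{(k)}$. On a Hausdorff étale space $Q$, its value is the homotopy colimit of $\Gamma_c(W;\mathcal K)$ over the open $W\subset Q$ that map injectively to $\Lambda^{(k)}$. These form a covering sieve of $Q$, so the value is naturally $\Gamma_c(Q;\mathcal K)$. The claim follows. ∎

Let $\mathcal S=\mathcal S_Y$ be the Godement resolution of $\mathbb C$, placed in degrees $\le0$. It is a complex of $\Lambda$-sheaves. Its terms are modules over the soft sheaf of rings of all functions on $Y$. Thus $\mathcal N\otimes\mathcal S$ has c-soft terms for every complex of sheaves $\mathcal N$. We define
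$$H_*(\Lambda;\mathbb C)=H_*\mathrm{Bar}(\Lambda;\mathcal S).$$
In finite cohomological dimension, [CM, 3.3–3.4] uses a c-soft truncation of $\mathcal S$. Its inclusion into $\mathcal S$ induces a quasi-isomorphism in each simplicial degree, so the definitions agree.

## 3. K-theory localized at a generator

There is a functor from C\*-algebras to spectra that represents K-theory and takes extensions to fibre sequences; see [J]. Smash it with $H\mathbb C$. A functor from a small category to $D(\mathbb C)$ is equivalent to a strict functor to complexes [HA, 1.3.4.25]. We thus obtain a functor $E$ from separable C\*-algebras to complexes. After replacing $E(B)$ by $\ker(E(B)\to E(0))$, it satisfies:

* $E(0)=0$, and $H_qE(B)=K_q(B)\otimes\mathbb C$ naturally;
* *exactness*: $\operatorname{cone}(E(I)\to E(B))\to E(B/I)$ is a quasi-isomorphism for each ideal $I$;
* *continuity*: $H_*E$ preserves inductive limits.

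Exactness gives Mayer–Vietoris for pairs of ideals.

Let $\mathbb Z/n$ act on $B$ with generator $\tau$. The integer $n$ is part of the data. Put $\zeta_n=e^{2\pi i/n}$. The dual automorphism of $B\rtimes\mathbb Z/n$ is $\hat\tau(bu^k)=\zeta_n^kbu^k$. Define
$$E^\sharp(B,\tau)=\ker\big(E(\hat\tau)-\zeta_n\big)\subset E(B\rtimes\mathbb Z/n),\qquad K^\sharp_*(B,\tau)=H_*E^\sharp(B,\tau).$$
This is a natural direct summand, so $E^\sharp$ is also exact and continuous.

If $\tau=\mathrm{id}$, then $B\rtimes\mathbb Z/n\cong B^n$ and $\hat\tau$ permutes the summands cyclically. With $\iota(b)=\frac1n\sum_kbu^k$, we get a natural quasi-isomorphism
$$\sum_{k=0}^{n-1}\zeta_n^{-k}E(\hat\tau^k\iota):E(B)\to E^\sharp(B,\mathrm{id}).\tag{2}$$

For a $C_0(U)$-algebra $B$, write $B_W$ for the ideal belonging to an open set $W$. Write $B|_K$ for the quotient belonging to a closed set $K$.

**Lemma 3.1.** *Let $\mathbb Z/n$ act compatibly on $U$ and on a $C_0(U)$-algebra $B$. If the generator $\tau$ has no fixed point in $U$, then $K^\sharp_*(B,\tau)=0$.*

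*Proof.* Each point has an orbit of some size $m>1$ dividing $n$. It has an invariant neighbourhood $O=W\sqcup\tau W\sqcup\dots\sqcup\tau^{m-1}W$ with $W$ open.

Let $v$ be the function equal to $\zeta_m^k$ on $\tau^kW$. For any invariant open $O'\subset O$, it defines a unitary multiplier of $B_{O'}\rtimes\mathbb Z/n$ that commutes with $B_{O'}$ and satisfies $vuv^*=\zeta_mu$. Thus $\hat\tau^{n/m}$ is inner and acts trivially on K-theory. It also acts on $K_*^\sharp(B_{O'},\tau)$ by $\zeta_m\ne1$, so this group vanishes. Mayer–Vietoris and continuity finish the proof. ∎

**Lemma 3.2.** *Let a finite group $F$ act on $B$. For $g\in F$ define $K^\sharp_*(B,g)$ using $n=\operatorname{ord}g$. The inclusions of crossed products induce an isomorphism from the coinvariants under conjugation,*
$$\Big(\bigoplus_{g\in F}K_*^\sharp(B,g)\Big)_F\xrightarrow{\ \cong\ }K_*(B\rtimes F)\otimes\mathbb C .$$

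*Proof.* The groups $\mathsf K(H)=K_*(B\rtimes H)\otimes\mathbb C$, for $H\le F$, have restriction and induction maps. They are modules over the rings $R(H)\otimes\mathbb C$ of class functions. Induction is the map given by inclusion, and the Frobenius and double coset formulas hold. For unital $B$ and $K_0$, these are the usual formulas for equivariant projective modules. The general case follows by unitization and suspension.

The dual automorphism acts on $\mathsf K(\langle g\rangle)$ as multiplication by the faithful character $g\mapsto\zeta_n^{\pm1}$, where the sign depends only on conventions. After reindexing by $g\mapsto g^{-1}$ if necessary, the summands are therefore $\delta_g\mathsf K(\langle g\rangle)$. Here $\delta_g$ is the indicator function of $g$.

Let $I:\bigoplus_g\delta_g\mathsf K(\langle g\rangle)\to\mathsf K(F)$ be the sum of the inductions, and put
$$\rho(y)=\Big(\frac{\operatorname{ord}g}{|F|}\,\delta_g\operatorname{res}_{\langle g\rangle}y\Big)_{g\in F}.$$
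The induced character formula gives $\sum_g\frac{\operatorname{ord}g}{|F|}\operatorname{ind}_{\langle g\rangle}^F\delta_g=1$. So $I\rho=\mathrm{id}$ by the Frobenius formula.

Now let $x\in\delta_g\mathsf K(\langle g\rangle)$ and expand $\delta_h\operatorname{res}_{\langle h\rangle}\operatorname{ind}x$ over double cosets $\langle h\rangle f\langle g\rangle$. A term vanishes unless $\langle h\rangle\cap f\langle g\rangle f^{-1}$ contains both $h$ and $fgf^{-1}$. In that case the two cyclic groups coincide, and the term still vanishes unless $h=fgf^{-1}$. Each surviving double coset has $\operatorname{ord}g$ elements and contributes $f\cdot x$. Hence
$$\rho I(x)=\frac1{|F|}\sum_{f\in F}f\cdot x .$$
Thus $I$ and $\rho$ are mutually inverse on coinvariants. ∎

Let $(A,\alpha)$ be a $G$-C\*-algebra and let $B_n$ be its pullback along $s:X_n\to X$. This is a $G\ltimes X_n$-algebra. It has a $C_0(X_n)$-linear action of $\mathbb Z/n$, whose generator $\tau$ acts on the fibre at $g$ by $\alpha_g$. The two actions commute, since $\alpha_h\alpha_g=\alpha_{hgh^{-1}}\alpha_h$. The cosheaf in Theorem B is
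$$M_A(V)=\bigoplus_{n\ge1}E^\sharp\big((B_n)_{V\cap X_n},\tau\big),\qquad V\subset\hat X\text{ open}.$$

## 4. Periodic bisections

A *periodic bisection* is a bisection $\gamma\subset G$, together with an integer $n\ge1$, such that
$$s(\gamma)=r(\gamma)=:U_\gamma,\qquad\gamma^n=U_\gamma,\qquad\gamma^k\cap X=\emptyset\quad(0<k<n).$$
Its powers form a proper open subgroupoid $\mathbb Z/n\ltimes U_\gamma$ of $G$. The set
$$V_\gamma=\{g\in\gamma:s(g)=r(g)\}$$
is open in $X_n$, and $s$ identifies it with the fixed point set in $U_\gamma$.

The sets $V_\gamma$ cover $\hat X$. To see this, let $g\in X_n$ and take a bisection $\beta\ni g$. Since $X$ is open and closed, $s(g)$ has an open neighbourhood $W$ with $\beta^nW=W$ and $\beta^kW\cap X=\emptyset$ for $0<k<n$, the products being taken in $G$. The set
$$U=\{y:\beta^k\cdot y\in W\text{ for }0\le k<n\}$$
is a $\beta$-invariant open neighbourhood of $s(g)$. Then $\beta U$ is periodic and contains $g$.

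Periodic bisections form a category $\mathrm{Per}(G)$. Morphisms exist only between objects with the same $n$. A morphism $\gamma\to\gamma'$ is a bisection $\sigma$ with $s(\sigma)=U_\gamma$ and $\sigma\gamma\sigma^{-1}\subset\gamma'$. The arrows of $\sigma$ conjugate $V_\gamma$ into $V_{\gamma'}$, giving a functor
$$\mathsf V:\mathrm{Per}(G)\to\mathrm{Emb}(\hat G),\qquad\gamma\mapsto V_\gamma .$$

**Proposition 4.1.**

1. *The functor $\mathsf V$ is admissible.*
2. *Let $Z$ be a $G$-space, and let $\pi:\mathrm{Per}(G)\to\mathrm{Per}(G\ltimes Z)$ send $\gamma$ to $\gamma\times_XZ$. Then $\mathsf V\pi$ is admissible.*
3. *Suppose an open set $W\subset X$ meets every orbit and $G|_W\cong F\ltimes W$ with $F$ finite. Let $F/\!/F$ be the conjugation groupoid, and let $\kappa:F/\!/F\to\mathrm{Per}(G)$ send $g$ to $\{g\}\times W$, with $n=\operatorname{ord}g$. Then $\mathsf V\kappa$ is admissible.*

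*Proof.* (1) We check the condition over $V_\delta$ for a fixed periodic bisection $\delta$. Let $O$ be the orbit space of $U_\delta$ under $\delta$, and let $e:V_\delta\to O$ be the natural map. Open subsets of $O$ correspond to invariant open sets $W\subset U_\delta$. Define presheaves on $O$ by
$$P_\gamma(W)=\operatorname{Hom}_{\mathrm{Per}(G)}(\delta W,\gamma).$$
A corepresentable functor has contractible homotopy colimit. So $\operatorname{colim}_\gamma P_\gamma$ is the terminal presheaf of spaces.

The functor $\mathsf V$ induces maps $e^*P_\gamma^+\to h_{V_\gamma}|_{V_\delta}$, natural in $\gamma$, where $+$ denotes sheafification. It suffices to show that these maps of sheaves of sets are bijective on stalks.

Let $g\in V_\delta$ and $x=s(g)$. Since $x$ is fixed, its invariant neighbourhoods form a basis at $x$. Writing $\sigma(y)$ for the arrow of $\sigma$ with source $y$, the stalk map is
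$$\operatorname{colim}_{W\ni x}\operatorname{Hom}(\delta W,\gamma)\to\{h\in G:s(h)=x,\ hgh^{-1}\in V_\gamma\},\qquad\sigma\mapsto\sigma(x).$$
It is injective because two bisections through the same arrow agree near it.

For surjectivity, take $h$ in the target. Comparing orders shows that $\gamma$ and $\delta$ have the same $n$. Choose a bisection $\beta\ni h$. The map $y\mapsto\beta(\delta\cdot y)\delta(y)\beta(y)^{-1}$ is defined and continuous near $x$, and sends $x$ into the open set $\gamma$. So for a small invariant $W\ni x$, the bisection $\beta W$ is a morphism $\delta W\to\gamma$.

(2) Let $q:\hat Z\to\hat X$ be the projection $(g,z)\mapsto g$ from the torsion loops of $G\ltimes Z$. Then $V_{\pi\gamma}=q^{-1}V_\gamma$ and $h_{V_{\pi\gamma}}=q^*h_{V_\gamma}$, naturally in $\gamma$. Apply $q^*$ to (1).

(3) The open sets $V_{\kappa g}=\{g\}\times W^g$ together meet every orbit of $\hat G$. Over $V_{\kappa g}$, the sheaf $h_{V_{\kappa g'}}$ is constant with value
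$$\{f\in F:fgf^{-1}=g'\}=\operatorname{Hom}_{F/\!/F}(g,g').$$
As a functor of $g'$ this is corepresentable, so its colimit is terminal. ∎

Define a functor on $\mathrm{Per}(G)$, and its homology, by
$$L_A(\gamma)=E^\sharp(A_{U_\gamma},\alpha_\gamma),\qquad T_*(G;A)=H_*\big(\operatorname{hocolim}_{\mathrm{Per}(G)}L_A\big).$$

**Corollary 4.2.** $T_*(G;A)\cong H_*(\hat G;M_A)$, *naturally in $A$. If $\theta:J\to\mathrm{Per}(G)$ is a functor with $\mathsf V\theta$ admissible, then $H_*(\operatorname{hocolim}_JL_A\theta)\to T_*(G;A)$ is an isomorphism.*

*Proof.* Restriction to the fixed point set is a $\mathbb Z/n$-equivariant surjection $A_{U_\gamma}\to(B_n)_{V_\gamma}$, natural in $\gamma$. Lemma 3.1 applies to its kernel. Hence $L_A\to M_A\mathsf V$ is an objectwise quasi-isomorphism. Now apply Lemma 2.1 to $\mathsf V$ and to $\mathsf V\theta$. ∎

## 5. Assembly and the proof of Theorem B(1)

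Let $C=A\rtimes_rG$. For open $U\subset X$, let $R(U)\subset M_2(C)$ be the closed linear span of
$$\begin{pmatrix}C_0(U)\,C\,C_0(U)&C_0(U)\,C\\ C\,C_0(U)&C\end{pmatrix}.$$
A bisection $\sigma$ defines a partial isometry $u_\sigma\in C^{**}$. Conjugation by $\operatorname{diag}(u_\sigma,1)$ makes $R$ a functor on $\mathrm{Emb}(G)$.

The lower right corner $C\to R(U)$ is full, so it is a K-theory isomorphism. It is a natural transformation from the constant functor $C$. The upper left corner gives maps $A_{U_\gamma}\rtimes\mathbb Z/n\to R(U_\gamma)$, natural on $\mathrm{Per}(G)$. We obtain
$$\operatorname{hocolim}_\gamma L_A(\gamma)\to\operatorname{hocolim}_\gamma E(R(U_\gamma))\xleftarrow{\ \simeq\ }\operatorname{hocolim}_\gamma E(C)\to E(C).$$
This zigzag is natural in $A$ and defines
$$a_A:T_*(G;A)\to K_*(A\rtimes_rG)\otimes\mathbb C .$$
On the image of $H_*L_A(\gamma)$, the map $a_A$ is induced by the inclusion $A_{U_\gamma}\rtimes\mathbb Z/n\subset C$. This holds because the two corner embeddings $C\to M_2(C)$ induce the same isomorphism on K-theory.

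Recall that $A$ is *proper* if it is a $G\ltimes Z$-algebra for a proper $G$-space $Z$.

**Proposition 5.1.** *If $A$ is proper, then $a_A$ is an isomorphism.*

*Proof.* Put $\Lambda=G\ltimes Z$. Under the standard identification $A\rtimes_rG=A\rtimes_r\Lambda$, the functors $L_A$ and $R$ for $G$ are those for $\Lambda$ composed with $\pi$. So $a_A$ factors as
$$T_*(G;A)\to T_*(\Lambda;A)\to K_*(A\rtimes_r\Lambda)\otimes\mathbb C .$$
The first map is an isomorphism by Proposition 4.1(2) and Corollary 4.2.

Suppose first that some open $W\subset Z$ meets every orbit and $\Lambda|_W\cong F\ltimes W$ with $F$ finite. Finite groups have no higher homology over $\mathbb C$. So Proposition 4.1(3) and Corollary 4.2 give
$$T_*(\Lambda;A)\cong\Big(\bigoplus_{g\in F}K^\sharp_*(A_W,g)\Big)_F .$$
The second map above is then the isomorphism of Lemma 3.2, followed by the map induced by $A_W\rtimes F\subset A\rtimes_r\Lambda$. This subalgebra is full and hereditary, so $a_A$ is an isomorphism.

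In general, every point of a proper $G$-space has an open neighbourhood $W$ with $\Lambda|_W\cong F\ltimes W$ for a finite group $F$ [BP, Proposition 3.2]. The case just treated applies to $A_O$ for every invariant open subset $O$ of the saturation of $W$.

As functors of invariant open sets $O\subset Z$, both $\operatorname{hocolim}L_{A_O}$ and $E(A_O\rtimes_rG)$ satisfy Mayer–Vietoris and continuity. For the second functor, note that $O\mapsto A_O\rtimes_rG$ takes unions to closed sums of ideals and finite intersections to intersections. Countably many of the saturations cover $Z$. Induction over finite unions, followed by passage to the limit, completes the proof. ∎

We use two results about Le Gall's triangulated category $KK^G$.

**(K1)** [PY1, Proposition A.4]. Every homotopy invariant, stable, split exact functor from $G$-C\*-algebras to an additive category factors uniquely through $KK^G$.

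**(K2)** [BP, Theorems B and C]. Let $\mathfrak P$ be the localizing subcategory generated by proper algebras. Let $\mathfrak N$ consist of the algebras whose restriction to every proper open subgroupoid $H$ is zero in $KK^H$. Every $A$ lies in a functorial exact triangle $P(A)\to A\to N(A)$ with $P(A)\in\mathfrak P$ and $N(A)\in\mathfrak N$. There is a natural isomorphism $K_*^{\rm top}(G;A)\cong K_*(P(A)\rtimes_rG)$, under which $P(A)\to A$ induces the assembly map.

*Proof of Theorem B(1).* An equivariant homomorphism that is a $KK^G$-equivalence induces isomorphisms on all $K_*(A_{U_\gamma}\rtimes\mathbb Z/n)$, by restriction and descent. It therefore induces an isomorphism on $T_*$. So $T_*$ is homotopy invariant and stable.

By exactness of $E^\sharp$, the functor $T_*$ takes extensions to long exact sequences. In particular it is split exact. Apply (K1) to $A\mapsto a_A$, with values in the category of linear maps. It follows that $T_*$ and the transformation $a$ extend to $KK^G$.

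Being half exact and homotopy invariant, each $T_q$ is exact on mapping cone sequences. It is thus a homological functor on $KK^G$. It also preserves countable direct sums. The same holds for $K_q(-\rtimes_rG)\otimes\mathbb C$.

Consequently, the algebras on all of whose suspensions $a$ is an isomorphism form a localizing subcategory. By Proposition 5.1 it contains $\mathfrak P$. If $N\in\mathfrak N$, then every $L_N(\gamma)$ is acyclic, so $T_*(G;N)=0$. Therefore
$$H_*(\hat G;M_A)\cong T_*(G;A)\cong T_*(G;P(A))\cong K_*(P(A)\rtimes_rG)\otimes\mathbb C\cong K_*^{\rm top}(G;A)\otimes\mathbb C .$$
All these isomorphisms are natural, and they identify $a_A$ with the complexified assembly map. ∎

## 6. From cosheaves to sheaves, and the proof of Theorem A

The *costalk* of a cosheaf $M$ at $y\in Y$ is $\operatorname{cone}(M(Y\setminus\{y\})\to M(Y))$. If $M=\Gamma_c(-;\mathcal K)$ and $\mathcal K$ has c-soft terms, the costalk is quasi-isomorphic to the stalk $\mathcal K_y$.

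**Lemma 6.1.** *If $\dim Y<\infty$, a map of cosheaves that is a quasi-isomorphism on all costalks is a quasi-isomorphism on all open sets.*

*Proof.* We use the classical minimal closed set argument. Let $Q$ be the cone of the map. For closed $K\subset Y$, put
$$N(K)=\operatorname{cone}(Q(Y\setminus K)\to Q(Y)).$$
Then $H_*N$ is contravariant, satisfies Mayer–Vietoris for closed sets, and takes decreasing intersections to colimits. It vanishes on points and on $\emptyset$.

We show that $H_*N(K)=0$ by induction on $\dim K$, which equals the small inductive dimension of $K$. Suppose $c\in H_*N(K)$ is nonzero. By Zorn's lemma there is a minimal closed $K'\subset K$ on which $c$ is nonzero. It contains distinct points $y,y'$.

Choose an open neighbourhood $O$ of $y$ in $K'$ with $y'\notin\bar O$ and $\dim\partial O<\dim K$. By minimality, $c$ vanishes on $\bar O$ and on $K'\setminus O$. By induction, $H_*N(\partial O)=0$. Mayer–Vietoris now shows that $c$ vanishes on $K'$, a contradiction.

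Taking $K=Y$ and then $K=Y\setminus V$ shows that $Q(V)$ is acyclic for every open $V$. ∎

Let $B$ be a $C_0(Y)$-algebra with a $C_0(Y)$-linear action $\tau$ of $\mathbb Z/n$. Let $\mathcal N(B)$ be the degreewise sheafification of $V\mapsto E^\sharp(B|_{\bar V},\tau)$. Its stalk at $y$ is the colimit of $E^\sharp(B|_K,\tau)$ over compact neighbourhoods $K$ of $y$. By continuity,
$$\mathcal N(B)_y\to E^\sharp(B_y,\tau)\quad\text{is a quasi-isomorphism.}\tag{3}$$

Put $M^c(V)=\operatorname{colim}_WE^\sharp(B_W,\tau)$, over open sets $W$ with compact closure in $V$. An element of $E^\sharp(B_W,\tau)$ determines a global section of $\mathcal N(B)$. This section is supported in $\bar W$, because $B_W\to B|_K$ is zero when $K\cap W=\emptyset$. We obtain maps
$$E^\sharp(B_V,\tau)\longleftarrow M^c(V)\longrightarrow\Gamma_c(V;\mathcal N(B)\otimes\mathcal S).\tag{4}$$

Suppose a groupoid $\Lambda$ with unit space $Y$ acts on $B$, commuting with $\tau$. Bisections transport small compact neighbourhoods and the corresponding quotients of $B$. Hence $\mathcal N(B)$ is a complex of $\Lambda$-sheaves, and (4) is natural on $\mathrm{Emb}(\Lambda)$.

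**Lemma 6.2.** *If $\dim Y<\infty$, both maps in (4) are quasi-isomorphisms.*

*Proof.* The left map is one by continuity, so $M^c$ is a cosheaf. On costalks at $y$, the right map factors as
$$\operatorname{cone}(M^c(Y\setminus\{y\})\to M^c(Y))\to\mathcal N(B)_y\xrightarrow{\ \simeq\ }\mathcal N(B)_y\otimes\mathcal S_y.$$
The composite of the first arrow with (3) is a quasi-isomorphism, by exactness of $E^\sharp$. So the first arrow is one too. Apply Lemma 6.1. ∎

The next lemma is the ordinary Chern character, with the coherence we need. It has no dimension hypothesis.

**Lemma 6.3.** *On the category of second countable locally compact Hausdorff spaces and open embeddings, the functors $V\mapsto E(C_0(V))$ and $V\mapsto E(\mathbb C)\otimes\Gamma_c(V;\mathcal S_V)$ are equivalent as functors to $D(\mathbb C)$.*

*Proof.* For compact metrizable $Z$, put
$$\Phi(Z)=E(C(Z)),\qquad\Psi(Z)=E(\mathbb C)\otimes\Gamma(Z;\mathcal S_Z).$$
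Use the construction above with $n=1$. Taking germs gives the left map, and the unit $\mathbb C\to C(Z)$ gives the right map, in
$$\Phi(Z)\to\Gamma\big(Z;\mathcal N(C(Z))\otimes\mathcal S_Z\big)\leftarrow\Psi(Z).$$
These maps are natural for pullback along all continuous maps.

Suppose $\dim Z<\infty$. The left map is a quasi-isomorphism by Lemma 6.2. The right map is one by Lemma 6.1, since (3) shows that $E(\mathbb C)\to\mathcal N(C(Z))_z$ is a quasi-isomorphism for every $z$.

For general $Z$, consider the category of maps from $Z$ to finite-dimensional compact metrizable spaces. It has finite limits, so it is cofiltered. The inverse limit of the targets is $Z$, because every such map factors through its image and the maps separate points.

By continuity of K-theory and of the sheaf cohomology of compact spaces, $\Phi$ and $\Psi$ are therefore left Kan extensions of their restrictions to finite-dimensional spaces. Here both are regarded as functors on the opposite category. Hence $\Phi\simeq\Psi$ on all compact metrizable spaces.

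Finally, one-point compactification turns open embeddings into pointed collapse maps. The two functors in the statement are naturally the fibres of $\Phi(V^+)\to\Phi(\infty)$ and $\Psi(V^+)\to\Psi(\infty)$. ∎

*Proof of Theorem A.* For $A=C_0(X)$ we have $B_n=C_0(X_n)$ and $\tau=\mathrm{id}$. By (2) and Lemma 6.3,
$$M_A\simeq E(\mathbb C)\otimes\Gamma_c(-;\mathcal S_{\hat X})$$
as functors on $\mathrm{Emb}(\hat G)$. Bott periodicity gives $E(\mathbb C)\simeq\bigoplus_{k\in\mathbb Z}\mathbb C[2k]$. Theorem B(1) and Lemma 2.2 now give (1). ∎

## 7. Spectral sequences and duality

Let $\Lambda$ have unit space of finite dimension $d$. For any complex $\mathcal N$ of $\Lambda$-sheaves, put
$$\mathbb H_*(\Lambda;\mathcal N)=H_*\mathrm{Bar}(\Lambda;\mathcal N\otimes\mathcal S).$$
Lemma 6.1, applied to the spaces of the nerve, shows that $\mathrm{Bar}$ preserves quasi-isomorphisms between complexes of c-soft sheaves. So this definition agrees with [CM, 3.9] on bounded below complexes. It also commutes with filtered colimits and has long exact sequences.

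Filter $\mathcal N$ by its good truncations $\mathcal N_{\ge q}$. The filtration is exhaustive, and its quotients are quasi-isomorphic to $\mathcal H_q(\mathcal N)$ placed in degree $q$. Moreover, $\mathbb H_m(\Lambda;\mathcal N_{\ge q})=0$ for $q>m+d$. We get a convergent spectral sequence
$$E^2_{pq}=H_p(\Lambda;\mathcal H_q(\mathcal N))\Longrightarrow\mathbb H_{p+q}(\Lambda;\mathcal N).\tag{5}$$

*Proof of Theorem B(2).* The space $\hat X$ embeds locally in $X$, so it has finite dimension. Define $\mathcal N_A$ to be $\mathcal N(B_n)$ on $X_n$. Its stalk homology is given by (3). Lemmas 6.2 and 2.2 give $H_*(\hat G;M_A)\cong\mathbb H_*(\hat G;\mathcal N_A)$. Apply Theorem B(1) and (5). ∎

*Proof of Theorem C.* (1) Let $\psi:\Lambda\to\Lambda'$ be a homomorphism of finite-dimensional groupoids. For bounded below $\mathcal N$, [CM, 4.2–4.4] constructs a complex $\mathcal L\psi_!\mathcal N$ of $\Lambda'$-sheaves with natural isomorphisms
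$$\mathbb H_*(\Lambda';\mathcal L\psi_!\mathcal N)\cong\mathbb H_*(\Lambda;\mathcal N),\qquad\mathcal H_q(\mathcal L\psi_!\mathcal N)_y\cong\mathbb H_q(y/\psi;\mathcal N).$$
With truncated Godement resolutions the construction is functorial. Both formulas extend to unbounded $\mathcal N$ by taking the colimit over its truncations.

Take $\psi=\hat\varphi:\hat G\to\hat G'$ and $\mathcal L_q=\mathcal H_q(\mathcal L\hat\varphi_!\mathcal N_A)$. The spectral sequence follows from (5) and Theorem B(2).

It remains to identify the stalk at a unit $x$. We have $x/\varphi=G\ltimes Z$, where
$$Z=\{(y,h):y\in X,\ h:x\to\varphi(y)\text{ in }G'\}.$$
The objects of both $x/\hat\varphi$ and $\widehat{x/\varphi}$ are the pairs $(g,h)$ with $g\in\hat X$, $\varphi(g)$ a unit, and $h:x\to\varphi(s(g))$. The $G$-actions agree, so these two groupoids coincide.

Let $A'$ be the pullback of $A$ to $Z$. Pullback of sections over compact neighbourhoods gives an equivariant map from the inverse image of $\mathcal N_A$ to $\mathcal N_{A'}$. By (3) it is a stalkwise quasi-isomorphism. Theorem B(2) for $x/\varphi$ now identifies $(\mathcal L_q)_x$ with $K_q^{\rm top}(x/\varphi;A')\otimes\mathbb C$.

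(2) The Verdier dual is the cochain complex of flabby $\hat G$-sheaves
$$(D\mathcal N_A)(V)=\operatorname{Hom}_{\mathbb C}\big(\Gamma_c(V;\mathcal N_A\otimes\mathcal S),\mathbb C\big).$$
The same formula gives its sections over any Hausdorff étale space above $\hat X$, since both sides are sheaves and agree locally. So the linear dual of $\mathrm{Bar}(\hat G;\mathcal N_A\otimes\mathcal S)$ is the product totalization of $\Gamma(\hat G^{(\bullet)};D\mathcal N_A)$.

This is the complex that computes Haefliger hypercohomology [CM, 2.7, 2.9], and we take it as the definition for unbounded coefficients. Since linear duality is exact, the claim follows from Theorem B(2).

(3) Each $V_\gamma$ is the fixed point set of a diffeomorphism of finite order. So $\hat X$ is a manifold with locally constant, $G$-invariant dimension. Poincaré duality [CM, 5.13], with complex coefficients, states that
$$\operatorname{Hom}_{\mathbb C}(H_p(\hat G_{[d]};\mathbb C),\mathbb C)\cong H^{p+d}(\hat G_{[d]};or_{\mathbb C}).$$
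Dualizing Theorem A gives the result. ∎
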